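\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
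\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{runningassumption}[equation]{Running Assumption}

\title[Special values and truncated Brown--Peterson spectra]{Special values and algebraic K-theory of truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a special value formula for truncated Brown--Peterson spectra at every height and prime. It expresses the multiplicative Euler characteristic of syntomic cohomology, in each weight, as an explicit product of factorials and greatest common divisors. As a consequence, the integral relative K-groups of connective complex K-theory satisfy
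$|\K_{2i}(\ku,\Z)|=((i-1)!)^2\,|\K_{2i-1}(\ku,\Z)_{\tors}|$ for all $i\ge 1$. For the Adams summand at an odd prime $p$, we determine the orders of the relative K-groups in all but two residue classes of degrees modulo $2p-2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Special values of zeta functions can be read off from the orders of algebraic K-groups. The model is Lichtenbaum's formula, now a theorem, which says that $|\zeta(1-2k)|$ is the ratio $|\K_{4k-2}(\Z)|/|\K_{4k-1}(\Z)|$ up to a power of two~\cite[Chapter~VI]{Wei13}. Morin~\cite{Mor24} found that topological Hochschild homology accounts for the factorials in special value formulas for arithmetic schemes, and Flach--Krause--Morin~\cite{FKM24} related these factorials to syntomic cohomology. There are also closed formulas for orders, or ratios of orders, of the K-groups of $\Z[x]/x^m$~\cite{AGH09} and of $\Z/p^m$~\cite{Ang15,AKN24}.

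At chromatic height $n$, the part of a ring of integers is played by the truncated Brown--Peterson spectrum $\BP\langle n\rangle$. Angelini-Knoll and Chaminadour~\cite{AKC26} propose extending Morin's work to these spectra, and they give this as a reason to compute their topological Hochschild homology. Computations of that kind appear in~\cite{AHL10,Lee22,ACH24,AKC26}.

The algebraic K-theory of these spectra is much better understood with finite coefficients than integrally. Modulo $(p,v_1)$ and for $p\ge5$, it was computed for the Adams summand $\ell=\BP\langle1\rangle$ by Ausoni--Rognes~\cite{AR02} and for $\ku$ by Ausoni~\cite{Aus10}. Hahn--Raksit--Wilson~\cite{HRW22} introduced syntomic cohomology for ring spectra, and Angelini-Knoll~\cite{AK26} computed it for $\BP\langle n\rangle$ modulo $(p,v_1,\dots,v_n)$. The ranks of the groups $\K_*(\ku)$ are known~\cite{AR12}, as is $\K_3(\ku)$~\cite{ADR08}. Angelini-Knoll and Bay{\i}nd{\i}r~\cite{AKB26} have studied the integral K-groups of connective Morava K-theory, also by means of relative syntomic cohomology. We know of no earlier formula, valid in infinitely many degrees, for the orders of the integral K-groups of $\ku$ or of $\BP\langle n\rangle$ with $n\ge1$.

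Here we prove a special value formula at all heights. It requires only an Euler characteristic of topological Hochschild homology, which can be found without knowing the individual groups.

Let $R$ be an $\E_1$-$\MU$-algebra form of $\BP\langle n\rangle$ with $n\ge 1$. More generally, let $R$ be any $p$-local $\E_1$-$\MU$-algebra whose homotopy is a polynomial quotient
\[
\pi_*R=\Z_{(p)}[y_1,\dots,y_n],\qquad |y_j|=2d_j>0,
\]
of $\pi_*\MU_{(p)}$. For $\BP\langle n\rangle$ we have $d_j=p^j-1$. Give $y_j$ and $dy_j$ the weight $d_j$, and let $\Omega^s_w$ be the group of $s$-forms of weight $w$ on this polynomial ring.

Let $H^s(i)$ be the cohomology of the relative syntomic complex $\Z_p(i)(R,\Z)$. These groups form the $\mathrm{E}_2$-page of a spectral sequence converging to the relative K-groups $\K_{2i-s}(R,\Z;\Z_p)$. The trace to topological Hochschild homology gives maps
\[
\tr\colon H^s(i)\longrightarrow \Omega^s_{i-s}\otimes\Q_p\,.
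\]

For a nonzero exponent vector $\alpha=(\alpha_1,\dots,\alpha_n)$, let $r$ be the number of its nonzero entries, let $g$ be their greatest common divisor, and let $m=i-1-\sum_j\alpha_jd_j$. Define the rational number
\begin{equation}\label{eq:Gamma}
\Gamma_R(i)=\prod_{\alpha\ne0}\ \prod_{s=0}^{m}\left(\frac{((m-s)!)^{\binom rs}}{g^{\binom{r-1}{s-1}}}\right)^{(-1)^s}.
\end{equation}
Only the finitely many $\alpha$ with $m\ge 0$ contribute. We write $a\doteq b$ when $a$ and $b$ have the same $p$-adic valuation.

\begin{theorem}\label{thm:main}
Let $R$ be as above and let $i\ge1$.
\begin{enumerate}
\item The $\Z_p$-module $H^s(i)$ is finitely generated, and it vanishes unless $1\le s\le\min(n+2,i-1)$.
\item The map $\tr$ has finite kernel, and its image contains $d\Omega^{s-1}_{i-s}\otimes\Z_p$ with finite index $\iota^s(i)$. Moreover $H^1(i)$ is torsion-free and $\iota^1(i)=1$.
\item We have
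\[
\prod_s\Big(\,|H^s(i)_{\tors}|\cdot\iota^s(i)\Big)^{(-1)^s}\doteq\Gamma_R(i)\,.
\]
\end{enumerate}
\end{theorem}

The indices $\iota^s(i)$ play the part of regulators. The factorials in \eqref{eq:Gamma} are the analogue of those in~\cite{Mor24}. For $p$ odd and $i$ even, the same formula holds for the global motivic cohomology of $R$, with right-hand side $\zeta(1-i)\,\Gamma_R(i)$. This is Corollary~\ref{cor:zeta}.

At height one the regulators are trivial and the spectral sequence collapses at every prime. We therefore obtain a statement about integral K-groups in all degrees.

\begin{theorem}\label{thm:ku}
Let $\K(\ku,\Z)$ be the fiber of $\K(\ku)\to\K(\Z)$. For every $i\ge1$ the group $\K_{2i}(\ku,\Z)$ is finite, and
\[
\frac{|\K_{2i}(\ku,\Z)|}{|\K_{2i-1}(\ku,\Z)_{\tors}|}=\big((i-1)!\big)^2 .
\]
For every $k\ge1$ we have, up to sign and a power of two,
\[
\frac{|\K_{4k-2}(\ku)|}{|\K_{4k-3}(\ku)_{\tors}|}=\big((2k-2)!\big)^2\cdot\mathrm{numerator}\,\zeta(1-2k)\,.
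\]
\end{theorem}

For the Adams summand we can separate the two orders in most degrees.

\begin{theorem}\label{thm:ell}
Let $p$ be odd, and let $i\ge2$ with $i\not\equiv2\pmod{p-1}$. Then $\K_{2i-3}(\ell,\Z;\Z_p)=0$, and $\K_{2i-2}(\ell,\Z;\Z_p)$ is finite of order
\[
|\K_{2i-2}(\ell,\Z;\Z_p)|\doteq\prod_{0<k<\frac{i-1}{p-1}}k\,\big(i-1-k(p-1)\big)\,.
\]
\end{theorem}

Corollary~\ref{cor:BP2} gives a ratio formula for the K-groups of $\BP\langle2\rangle$. We do not determine the group structures, the odd torsion in Theorem~\ref{thm:ku}, or the indices $\iota^s(i)$ for $s\ge2$.

The proof rests on an idea of Brun~\cite{Bru01}. The cyclotomic Frobenius multiplies the filtration degree of a filtered ring by $p$, so it vanishes on the associated graded in positive degrees. This idea also underlies the order formulas of~\cite{Ang15,AKN24}. To apply it one weight at a time, we need a filtration of $R$ that is compatible with the motivic filtration of~\cite{HRW22}. We obtain one by descending along a filtered polynomial algebra over $\MU$. The use of such algebras as alternative bases for descent is borrowed from Angelini-Knoll--Hahn--Wilson~\cite{AKHW24}.

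\subsection{Outline}
Section~\ref{sec:recollections} collects the results that we cite. In Section~\ref{sec:bounding} we construct a finite filtration of relative syntomic cohomology whose layers do not involve the Frobenius. In Section~\ref{sec:special} we analyze the layers and prove Theorem~\ref{thm:main}. Section~\ref{sec:K} contains the applications to algebraic K-theory.

\subsection{Conventions}
Fix a prime $p$. Except in Theorem~\ref{thm:ku}, its proof and Example~\ref{ex:low}, spectra are $p$-local, and $\MU$ and $\Z$ stand for their $p$-localizations. The spectra $\TC^-$, $\TP$ and $\TC$ are $p$-completed. For a functor $E$, we write $E(R,\Z)$ for the fiber of $E(R)\to E(\Z)$.

A filtered spectrum $Y$ is a diagram $\cdots\to Y^1\to Y^0$ with layers $\gr^wY=Y^w/Y^{w+1}$. The tensor product of filtered spectra is Day convolution. We regard a spectrum as a filtered spectrum with $Y^w=0$ for $w>0$. We call $Y$ \emph{even}, respectively \emph{torsion-free}, if the homotopy groups of every $Y^w$ are concentrated in even degrees, respectively torsion-free.

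A graded spectrum $M$ has weight $w$ part $M_w$. It determines the filtered spectrum $w\mapsto\bigoplus_{u\ge w}M_u$. This functor is symmetric monoidal and preserves colimits.

We identify a cosimplicial abelian group with its cochain complex. For a complex $C$ with finite total cohomology, we put $\chi(C)=\prod_s|H^s(C)|^{(-1)^s}$. For an $\E_\infty$-ring $B$, possibly graded or filtered, we write
\[
B_q=B^{\otimes_{\THH(B)}(q+1)}=\THH(B/B^{\otimes(q+1)})\,.
\]
This is a cosimplicial $\E_\infty$-ring with $S^1$-action. The letters $q$ and $r$, as subscripts, always denote cosimplicial degrees.

\section{Recollections}\label{sec:recollections}

For a filtered spectrum $Y$ with $S^1$-action, let $Y^\phi$ be the filtered spectrum
\[
(Y^\phi)^w=(Y^{pw})^{tC_p}
\]
with the residual action of $S^1\cong S^1/C_p$. The functor $(-)^\phi$ is lax symmetric monoidal.

\begin{theorem}[{\cite{NS18}, \cite[\S3 and Appendix~A]{AMMN22}}]\label{thm:filteredTHH}
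Topological Hochschild homology is a symmetric monoidal functor on filtered $\E_1$-rings, and it commutes with $\gr$. There is a monoidal $S^1$-equivariant transformation $\varphi\colon\THH\to\THH^\phi$, which is the cyclotomic Frobenius at level $0$.
\end{theorem}

If $Y$ is a bounded below spectrum with $S^1$-action, then $(Y^{tC_p})^{hS^1}\simeq(Y^{tS^1})^\wedge_p$ by~\cite[Lemma~II.4.2]{NS18}. For a connective ring spectrum, $\TC$ is the fiber of $\can-\varphi\colon\TC^-\to\TP$. The trace induces an equivalence $\K(R,\Z)^\wedge_p\simeq\TC(R,\Z)$ by the theorem of Dundas--Goodwillie--McCarthy~\cite{DGM13}.

\begin{proposition}[{\cite[\S\S2.6, 4.2]{HW22}, \cite[\S3]{ABM23}}]\label{prop:MUy}
For each $d\ge1$ there is a graded $\E_\infty$-$\MU$-algebra $\MU[y]$ with homotopy $\MU_*[y]$, where $y$ has degree $2d$ and weight $d$. For every $x\in\pi_{2d}\MU$ there is a map $\MU[y]\to\MU$ of ungraded $\E_2$-$\MU$-algebras sending $y$ to $x$.
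\end{proposition}

The reason for the second statement is that the double bar construction of $\MU[y]$ is a divided power algebra on one even class. Hence $\MU[y]$ has only even-dimensional $\E_2$-cells, the first of which is $y$, and all obstructions lie in odd homotopy groups of $\MU$.

We need two descent computations.

\begin{proposition}\label{prop:THHZ}
Let $D^q=\pi_*\big(\THH(\Z)\otimes_{\THH(\MU)}\MU_q\big)$. These groups are even, torsion-free and of finite type, and $D^\bullet_0=\Z$. For $m\ge1$ the complex $D^\bullet_{2m}$ is quasi-isomorphic to $(\Z/m)[-1]$.
\end{proposition}

\begin{proof}
The first claim is the case $n=0$ of~\cite[\S2.4]{AK26}. It is also shown there that $H^*(D^\bullet/p)=\F_p[\mu^p]\langle\lambda_1\rangle$, which lies in cohomological degrees $0$ and $1$. By finite generation, $H^s(D^\bullet)=0$ for $s\ge2$, so the descent spectral sequence for $\THH(\Z)$ collapses. Now use B\"okstedt's theorem~\cite{Bok85} that $\THH_{2m-1}(\Z)=\Z/m$ and $\THH_{2m}(\Z)=0$ for $m\ge1$.
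\end{proof}

Suppose that $Y$ is an even spectrum with $S^1$-action. The Tate spectral sequence gives $P=\pi_{2i}Y^{tS^1}$ a filtration with
\begin{equation}\label{eq:Tate}
P^{\ge j}/P^{\ge j+1}=\pi_{2j}Y\qquad\text{and}\qquad P^{\ge i}=\pi_{2i}Y^{hS^1}.
\end{equation}

\begin{proposition}\label{prop:deRham}
Let $A$ be a graded $\E_\infty$-$\Z$-algebra with $\pi_*A=\Z[y_1,\dots,y_n]$, where $y_j$ has degree $2d_j$ and weight $d_j$. Put $\bar A_q=\HH(A/A^{\otimes_\Z(q+1)})$. Then $\pi_*\bar A_q$ is even and free over $\Z$. For all $i$ and $w$, the complex $\pi_{2i}((\bar A_\bullet)_w)^{tS^1}$ is quasi-isomorphic to the de Rham complex $\Omega^*_w$. The $j$-th step of the filtration \eqref{eq:Tate} corresponds to $\Omega^{\ge j-w}_w$. In particular,
\[
\pi_{2j}(\bar A_\bullet)_w\simeq\Omega^{j-w}_w[-(j-w)]\,.
\]
\end{proposition}

\begin{proof}
Shifting weight $w$ by $-2w$ is a symmetric monoidal equivalence of graded $\Z$-modules~\cite[\S3.3]{Rak20}. It turns $A$ into an ordinary polynomial ring. The kernel of $A^{\otimes(q+1)}\to A$ is then generated by a regular sequence, so $\pi_*\bar A_q$ is a divided power algebra over $A$ on even classes. By~\cite[Theorem~1.1]{Ant19}, $\pi_{2i}\bar A_q^{tS^1}$ is the divided power envelope of this kernel, with its divided power filtration. No completion is needed in a fixed weight. As $q$ varies we obtain the \v{C}ech--Alexander complex, and the filtered Poincar\'e lemma~\cite[\S\S6--7]{BO78} identifies it with the de Rham complex.
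\end{proof}

The last result is needed only in Section~\ref{sec:separate}. Recall that $\Z_p(*)(R)$ has iterated cofibers by $p,v_1,v_2,\dots$, where $v_k$ has cohomological degree $0$ and raises $i$ by $p^k-1$.

\begin{theorem}[{\cite[Theorem~B]{AK26}}]\label{thm:AK}
Let $n\ge0$ and let $R$ be an $\E_1$-$\MU$-algebra form of $\BP\langle n\rangle$. The cohomology of $\Z_p(*)(R)/(p,v_1,\dots,v_n)$ vanishes in negative weights and in cohomological degrees above $n+2$. In degree $n+2$ it is the free $\F_p[v_{n+1}]$-module on the class $\partial\lambda_1\cdots\lambda_{n+1}$, which has weight $p+p^2+\dots+p^{n+1}$.
\end{theorem}

\section{Bounding syntomic cohomology of \texorpdfstring{$\BP\langle n\rangle$}{BP<n>}}\label{sec:bounding}

\begin{runningassumption}\label{runningassumption}
From now on, $R$ is an $\E_1$-$\MU$-algebra such that $\pi_*\MU\to\pi_*R$ is surjective and $\pi_*R=\Z[y_1,\dots,y_n]$ with $|y_j|=2d_j>0$. We allow $n=\infty$, provided that each degree contains finitely many generators.
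\end{runningassumption}

Besides the forms of $\BP\langle n\rangle$, this covers $\MU$, $\BP$ and $\ku$. The required algebra structures come from the $\E_2$-orientations of~\cite{CM15}.

Let $B=\MU[y_1,\dots,y_n]$ be the tensor product over $\MU$ of the graded algebras of Proposition~\ref{prop:MUy}. Choose lifts of the $y_j$ to $\pi_*\MU$. They give a map $B\to\MU$ of $\E_2$-$\MU$-algebras. Restricting along this map makes $R$ an $\E_1$-$B$-algebra, compatibly with its $\MU$-algebra structure.

Let $\cB$ be the filtered $\E_\infty$-ring determined by the grading of $B$. Put
\[
\cR=R\otimes_B\cB,\qquad X=\THH(\cR),\qquad X_q=X\otimes_{\THH(\cB)}\cB_q\,.
\]
Then $\cR^0=R$. The $y_j$ form a regular sequence, so base change along the augmentation $y_j\mapsto0$ gives $R\otimes_B\MU=\Z$. Hence $\gr\,\cR$ is the graded $B$-algebra
\[
A=\Z\otimes_\MU B\,.
\]
We will see that $\gr^wX_q$ is even. Using the filtration \eqref{eq:Tate}, we set
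\[
P_w=\pi_{2i}(\gr^wX_\bullet)^{tS^1}\qquad\text{and}\qquad E_w(i)=(P_w/P_w^{\ge i})\otimes\Z_p\,.
\]
This section establishes the following proposition.

\begin{proposition}\label{prop:filtration}
The spectrum $\TC(R,\Z)$ has a complete and exhaustive filtration with layers $\Z_p(i)(R,\Z)[2i]$. Each complex $\Z_p(i)(R,\Z)$ has a filtration
\[
\cdots\to F^3\to F^2\to F^1=\Z_p(i)(R,\Z)
\]
with $F^w=0$ for $w\ge i$, and with
\[
F^w/F^{w+1}\simeq E_w(i)[-1]\,.
\]
The trace refines to a filtered map $F^w\to\pi_{2i}X^w_\bullet\otimes\Z_p$. On layers, this is the connecting map $(P_w/P_w^{\ge i})[-1]\to P_w^{\ge i}/P_w^{\ge i+1}$, tensored with $\Z_p$.
\end{proposition}

Two lemmas are needed first. Let $H$ be a filtered $\E_\infty$-ring, and let $H(u)$ be the free $H$-module on a generator at level $u$. We say that an $H$-module \emph{has even cells} if it is a sequential colimit of modules, starting from zero, whose successive quotients are sums of modules $\Sigma^{2k}H(u)$. Tensoring over $H$ with such a module preserves the class of even modules. It also preserves the class of modules that are both even and torsion-free.

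\begin{lemma}\label{lem:descent}
Let $H\to C$ be a map of filtered $\E_\infty$-rings with $S^1$-action. Assume that its cofiber $\bar C$ has even cells as a nonequivariant $H$-module. Let $Y$ be an even $H$-module with $S^1$-action, and let $\Phi$ be one of the functors $\pi_*$, $\pi_*(-)^{hS^1}$ or $\pi_*(-)^{tS^1}$. Then $Y\otimes_HC^{\otimes_H(q+1)}$ is even for all $q$, and for each $w$ the map
\[
\Phi(Y^w)\longrightarrow\Phi\big((Y\otimes_HC^{\otimes_H(\bullet+1)})^w\big)
\]
is a resolution.
\end{lemma}

\begin{proof}
All tensor products are over $H$. Any tensor product of $Y$ with copies of $C$ and $\bar C$ is even. The functor $\Phi$ takes cofiber sequences of even spectra to short exact sequences. At each level $w$ we therefore have exact sequences
\[
0\to\Phi(Y\otimes\bar C^{\otimes k})\to\Phi(Y\otimes\bar C^{\otimes k}\otimes C)\to\Phi(Y\otimes\bar C^{\otimes(k+1)})\to0\,.
\]
Splicing them gives the normalized cochain complex of the cosimplicial group in the statement.
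\end{proof}

\begin{lemma}\label{lem:even}
\leavevmode
\begin{enumerate}
\item The cofibers of $\THH(\cB)\to\cB$ and $\THH(\MU)\to\MU$ have even cells, all of positive dimension.
\item The ring $B_q$ is a free $\MU_q$-module on even classes, and $\Z\otimes_{\MU_q}B_q\simeq\bar A_q$.
\item There is an isomorphism of cosimplicial graded groups
\[
\pi_*\gr\,X_\bullet\cong D^\bullet\otimes_{\pi_*\MU_\bullet}\pi_*B_\bullet\,.
\]
Each $X_q^w$ is $2w$-connective, even and torsion-free.
\item The spectrum $\THH(R/\MU)$ is even and torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We work with the graded ring $H=\THH(B)$. The case of $\MU$ is the case with no variables. The ring $H$ is connective with $\pi_0H=\Z$. So a connective $H$-module $M$ for which $\pi_*(\Z\otimes_HM)$ is free has a cell structure with one cell for each basis element.

Put $H'=\Z\otimes_BH=\Z\otimes_{\Z\otimes B}\Z$. Since $\pi_*(\Z\otimes B)$ is polynomial on even classes, $\pi_*H'$ is exterior on odd classes. The K\"unneth spectral sequence for $\Z\otimes_HB=\Z\otimes_{H'}\Z$ is therefore a divided power algebra on even classes of positive degree. It collapses, and the claim follows.

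(2) The equivalence is base change for relative topological Hochschild homology. By Proposition~\ref{prop:deRham}, the $\MU_q$-module $B_q$ has even cells. The ring $\MU_q$ is even by (1) and Lemma~\ref{lem:descent}, so all attaching maps vanish.

(3) We have $\gr\,X=\THH(A)=\THH(\Z)\otimes_{\THH(\MU)}\THH(B)$. Hence
\[
\gr\,X_q\simeq\big(\THH(\Z)\otimes_{\THH(\MU)}\MU_q\big)\otimes_{\MU_q}B_q\,,
\]
and (2) gives the isomorphism. In particular $\gr\,X_q$ is even and torsion-free. The property that level $w$ is $2w$-connective holds for $\cB$, and it is preserved by tensor products and colimits. So it holds for $\cR$ and for $X_q$. Each homotopy group of $X^w_q$ is thus a finite extension of homotopy groups of layers.

(4) The Whitehead filtrations of $R$ and $\MU$ give a spectral sequence converging from $\HH_*(\pi_*R/\pi_*\MU)$ to $\THH_*(R/\MU)$. The kernel of $\pi_*\MU\to\pi_*R$ is generated by a regular sequence. The initial page is therefore a divided power algebra over $\pi_*R$ on even classes.
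\end{proof}

We now write out the motivic filtration of~\cite{HRW22} in a form that carries the additional index $w$.

\begin{construction}\label{con:motivic}
Let $(\cC,\cS)$ be one of the pairs $(\MU,R)$, $(\cB,\cR)$ or $(\MU,\Z)$. Put $H=\THH(\cC)$, $Y=\THH(\cS)$ and $Y_q=Y\otimes_H\cC_q$. By Lemma~\ref{lem:even} and Proposition~\ref{prop:THHZ}, each $Y_q$ is even and torsion-free. Define
\[
\fil^i\TC^{-,w}=\Tot\,\tau_{\ge2i}\big((Y_\bullet^w)^{hS^1}\big)^\wedge_p\,,\qquad
\fil^i\TP^{w}=\Tot\,\tau_{\ge2i}\big((Y_\bullet^w)^{tS^1}\big)^\wedge_p\,.
\]
By Lemma~\ref{lem:even}(1), the connectivity of the fibers of $Y\to\Tot_kY_\bullet$ tends to infinity with $k$. These are therefore complete and exhaustive filtrations of the $p$-completions of $(Y^w)^{hS^1}$ and $(Y^w)^{tS^1}$. The map $\can$ respects them.

To define the Frobenius, put $Z_r=(Y_r)^\phi$. This filtered spectrum is even, because the Tate cohomology of $C_p$ with torsion-free trivial coefficients lies in even degrees. It is an $H$-module through $\varphi\colon H\to H^\phi$. By Theorem~\ref{thm:filteredTHH}, the composite $Y\to Y^\phi\to Z_r$ is $H$-linear and equivariant. We obtain maps
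\[
\Tot_q\tau_{\ge2i}(Y_q^w)^{hS^1}\longrightarrow
\Tot_{q,r}\tau_{\ge2i}\big((Z_r\otimes_H\cC_q)^w\big)^{hS^1}
\longleftarrow\Tot_r\tau_{\ge2i}(Z_r^w)^{hS^1}.
\]
The backward arrow is an equivalence. Indeed, for fixed $r$ it is an equivalence on each Postnikov layer, by Lemma~\ref{lem:descent}. The right-hand term is $\fil^i\TP^{pw}$, which is $p$-complete. We have thus constructed a map
\begin{equation}\label{eq:Frob}
\varphi\colon\fil^i\TC^{-,w}\longrightarrow\fil^i\TP^{pw}.
\end{equation}
It is natural in $i$, in $w$ and in the pair, and it recovers the usual Frobenius as $i\to-\infty$.

Compose \eqref{eq:Frob} with the structure map from level $pw$ to level $w$, and let $\fil^i\TC^w$ be the fiber of $\can-\varphi$. Write its $i$-th layer as $\Z_p(i)(\cS/\cC)^w[2i]$. On layers the diagram above consists of maps of cochain complexes, so $\Z_p(i)(\cS/\cC)^w$ is a complex of abelian groups. The \emph{trace} is the composite
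\[
\Z_p(i)(\cS/\cC)^w\to\big(\pi_{2i}(Y^w_\bullet)^{hS^1}\big)^\wedge_p\to\pi_{2i}Y^w_\bullet\otimes\Z_p\,.
\]
Finally, put $\Z_p(i)(R)=\Z_p(i)(R/\MU)^0$ and $\Z_p(i)(\Z)=\Z_p(i)(\Z/\MU)^0$.
\end{construction}

\begin{remark}
The complex $\Z_p(i)(R)$ is the $\MU$-based syntomic cohomology of~\cite{HRW22,AKHW24,AK26}. One may also describe its Frobenius termwise, using a cover that is itself cyclotomic. For such a cover the action map $Z_q\otimes_H\cC_q\to Z_q$ inverts the backward arrow above, so the two descriptions agree.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:filtration}]
There are maps of pairs $(\MU,R)\to(\cB,\cR)\to(\MU,\Z)$.

We claim that the first map induces equivalences on all the filtrations at level $0$. Put $H=\THH(B)$ and $C=H\otimes_{\THH(\MU)}\MU$. The cofibers of $H\to C$ and $H\to B$ both have even cells. We must compare the two cosimplicial spectra
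\[
\THH(R)\otimes_HC^{\otimes_H(\bullet+1)}\longrightarrow\THH(R)\otimes_HB^{\otimes_H(\bullet+1)},
\]
both of which are even. Tensor both sides over $H$ with $B^{\otimes_H(r+1)}$ and apply one of the functors $\Phi$ of Lemma~\ref{lem:descent}. By that lemma, totalizing over $r$ recovers the original map. By the same lemma, for fixed $r$ we have a map between two resolutions of $\Phi(\THH(R)\otimes_HB^{\otimes_H(r+1)})$. This proves the claim.

By Lemma~\ref{lem:even}(3), the cofiber sequences $X_q^{w+1}\to X_q^w\to\gr^wX_q$ consist of even spectra. They therefore give short exact sequences after applying $\Phi$. The second map of pairs identifies $\gr^0X_q$ with $\THH(\Z)\otimes_{\THH(\MU)}\MU_q$. It follows that $\fil^*\TC^1$ is a complete and exhaustive filtration of $\TC(R,\Z)$. It also follows that the complexes
\[
F^w=\Z_p(i)(\cR/\cB)^w
\]
satisfy $F^1\simeq\Z_p(i)(R,\Z)$.

Let $w\ge1$. By \eqref{eq:Frob}, the map induced by $\varphi$ on $w$-th layers factors through
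\[
\fil^i\TP^{pw}/\fil^i\TP^{pw+p}\longrightarrow\fil^i\TP^{w}/\fil^i\TP^{w+1}.
\]
This map is null because $pw\ge w+1$. So $F^w/F^{w+1}$ is the fiber of $\can$ alone, which is the $p$-completion of the inclusion $P_w^{\ge i}\to P_w$. This gives the equivalence with $E_w(i)[-1]$. The equivalence is compatible with the projection to $P_w^{\ge i}$, so it also gives the description of the trace.

It remains to show that $F^w=0$ for $w\ge i$. Since $\gr^wX_q$ is $2w$-connective, $E_w(i)=0$ in this range. By connectivity again, the limits over $w$ of $X_q^w$ and of $(X^w_q)_{hS^1}$ vanish. Hence so do the limits of the homotopy fixed points and of the Tate constructions. All these spectra are even, so $\lim$ and $\lim^1$ of their homotopy groups vanish separately. Therefore $\lim_wF^w=0$, and the claim follows.
\end{proof}

\section{Special values at height \texorpdfstring{$n$}{n}}\label{sec:special}

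We now prove Theorem~\ref{thm:main}. In Section~\ref{sec:layers} we compare the layers $E_w(i)$ with truncated de Rham complexes. In Section~\ref{sec:Euler} we multiply their Euler characteristics. Throughout this section, differential forms have coefficients in $\Z_p$.

\subsection{Computing the layers}\label{sec:layers}

The augmentation $\THH(\Z)\otimes_{\THH(\MU)}\MU_q\to\Z$ induces an equivariant cosimplicial map
\[
\lambda\colon\gr\,X_\bullet\longrightarrow\Z\otimes_{\MU_\bullet}B_\bullet=\bar A_\bullet\,.
\]
By Proposition~\ref{prop:deRham}, it induces a map $E_w(i)\to\Omega_w^{\le i-1-w}$. Let $J_w(i)$ be the fiber of this map.

\begin{lemma}\label{lem:layers}
The map $\pi_{2j}\gr^wX_\bullet\to\pi_{2j}(\bar A_\bullet)_w$ is a rational quasi-isomorphism. The complex $J_w(i)$ has a finite filtration with one layer
\[
(\Omega^s_w/m)[-s-1]
\]
for each pair of integers $s\ge0$ and $m\ge1$ with $w+s+m\le i-1$.
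\end{lemma}

\begin{proof}
Let $\bar D^\bullet\subset D^\bullet$ be the part in positive degrees. By Lemma~\ref{lem:even}, the map $\pi_*\lambda$ is surjective with kernel $\bar D^\bullet\otimes_{\pi_*\MU_\bullet}\pi_*B_\bullet$.

Filter the free $\pi_*\MU_q$-module $\pi_*(B_q)_w$ by the submodules generated in degrees $\le 2e$. This filtration is cosimplicial, and its layers are $\pi_*\MU_q\otimes_\Z\pi_{2e}(\bar A_q)_w$. In weight $w$ and degree $2j$, the kernel of $\pi_*\lambda$ therefore has a finite filtration with layers
\[
D^\bullet_{2m}\otimes_\Z\pi_{2e}(\bar A_\bullet)_w\,,\qquad m\ge1,\quad m+e=j\,.
\]
Write $e=w+s$. By the Eilenberg--Zilber theorem and Propositions~\ref{prop:THHZ} and~\ref{prop:deRham}, this layer is quasi-isomorphic to $(\Omega_w^s/m)[-s-1]$. The first claim follows. The second follows from \eqref{eq:Tate}, by letting $j$ range over the integers less than $i$.
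\end{proof}

Rationally, the $w$-th layer of $\pi_{2i}X^0_\bullet$ thus has cohomology $\Omega^{i-w}_w$, in degree $i-w$ only. The differentials of the associated spectral sequence raise both $w$ and the cohomological degree, so they vanish. We obtain an isomorphism
\begin{equation}\label{eq:HKR}
H^s(\pi_{2i}X^0_\bullet)\otimes\Q_p\cong\Omega^s_{i-s}\otimes\Q\,.
\end{equation}
This is the rational Hochschild--Kostant--Rosenberg isomorphism, and we use it to define the map $\tr$ of the introduction.

\begin{lemma}\label{lem:top}
Let $w\ge1$ and suppose that $t=i-1-w\ge0$.
\begin{enumerate}
\item The groups $H^k(E_w(i))$ vanish unless $0\le k\le\min(n+1,t)$, and they are finite for $k<t$. If $t>0$, then $H^0(E_w(i))=0$.
\item There is an isomorphism $H^{t+1}(F^w)\cong\Omega^t_w/d\Omega^{t-1}_w$. Under it, the trace to $\Omega^{t+1}_w\otimes\Q$ is the de Rham differential, up to sign.
\end{enumerate}
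\end{lemma}

\begin{proof}
We have $\Omega^s_w/m=0$ for $m<p$. By Lemma~\ref{lem:layers}, the cohomology of $J_w(i)$ is therefore finite and lies in degrees $1\le k\le\min(n+1,t-1)$. The de Rham cohomology $H^k(\Omega^*_w)$ is finite because $w>0$, and it is zero for $k=0$. This proves (1). It also shows that $H^t(E_w(i))\cong\Omega^t_w/d\Omega_w^{t-1}$.

By (1) and Proposition~\ref{prop:filtration}, the complex $F^{w+1}$ has cohomology in degrees $\le t$. Hence $H^{t+1}(F^w)\cong H^t(E_w(i))$. On this layer the trace is a connecting map. The map $\lambda$ identifies it with the connecting map $\Omega^{\le t}_w[-1]\to\Omega_w^{t+1}[-t-1]$, which is $\pm d$.
\end{proof}

\subsection{Computing the Euler characteristic}\label{sec:Euler}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C=\Z_p(i)(R,\Z)$. Part (1) follows from Proposition~\ref{prop:filtration} and Lemma~\ref{lem:top}. The same results show that $C/F^{i-1}$ has no cohomology in degrees $\le1$ when $i\ge2$. Hence $H^1(C)=H^1(F^{i-1})=\Omega^0_{i-1}$, and the trace on this group is $\pm d$. This proves the last sentence of (2).

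Let $1\le w\le i-1$ and $t=i-1-w$. The torsion subgroup of $\Omega^t_w/d\Omega^{t-1}_w$ is $H^t(\Omega^*_w)$. Choose a free complement $L_w$, so that $d\colon L_w\to d\Omega^t_w$ is an isomorphism. By Lemma~\ref{lem:top}(2), the inclusion of $L_w$ is realized by a map $L_w[-(i-w)]\to F^w$. Together these give a filtered map
\[
L=\bigoplus_{w=1}^{i-1}L_w[-(i-w)]\longrightarrow C\,.
\]
Let $C'$ be its cofiber. The $w$-th layer of $C'$ is the cofiber of $L_w[-t-1]\to E_w(i)[-1]$. It has finite cohomology, and by Lemma~\ref{lem:layers}
\begin{align*}
\chi(\gr^wC')&=\chi(J_w(i))^{-1}\prod_{s=0}^{t}|H^s(\Omega_w^*)|^{(-1)^{s+1}}\\
&\doteq\prod_{s=0}^{t}\left(\frac{((t-s)!)^{\rk\Omega^s_w}}{|H^s(\Omega^*_w)|}\right)^{(-1)^s}.
\end{align*}

The de Rham complex is a direct sum indexed by exponent vectors $\alpha$. If $\alpha$ has $r$ nonzero entries, the corresponding summand is the Koszul complex on those entries. After a change of basis it is the Koszul complex on $(g,0,\dots,0)$, where $g$ is their greatest common divisor. It has rank $\binom rs$ in degree $s$, and its cohomology there is $(\Z_p/g)^{\binom{r-1}{s-1}}$. Multiplying over $w$ gives
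\begin{equation}\label{eq:chi}
\chi(C')\doteq\Gamma_R(i)\,.
\end{equation}

Since $C'$ has finite cohomology, each map $L_{i-s}\to H^s(C)$ is a rational isomorphism. It is injective because its source is free. Hence $H^s(C')=H^s(C)/L_{i-s}$. By Lemma~\ref{lem:top}(2), the trace carries $L_{i-s}$ isomorphically onto $d\Omega^{s-1}_{i-s}$. The kernel of the trace is therefore the torsion subgroup, which proves the rest of (2). We also get
\[
|H^s(C')|=|H^s(C)_{\tors}|\cdot\iota^s(i)\,.
\]
Now (3) follows from \eqref{eq:chi}.
\end{proof}

\begin{example}\label{ex:n1}
Suppose that $n=1$ and $|y_1|=2d$. For $\alpha=(k)$ we have $r=1$, $g=k$ and $m=i-1-kd$. The factor in \eqref{eq:Gamma} is $1$ if $m=0$, and it is $m!\cdot k/(m-1)!=km$ if $m\ge1$. Thus
\[
\Gamma_R(i)=\prod_{0<k<\frac{i-1}{d}}k\,(i-1-kd)\,.
\]
For $d=1$ and $i\ge 2$ this is $((i-2)!)^2$.
\end{example}

\begin{example}\label{ex:n2}
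Suppose that $n=2$. The vectors with one nonzero entry contribute the products of Example~\ref{ex:n1} for $d=d_1$ and $d=d_2$. A vector $(a,b)$ with $a,b\ge1$ contributes $1$ if $m=0$, $\gcd(a,b)$ if $m=1$, and $m/(m-1)$ if $m\ge2$.
\end{example}

To bring in the zeta function we pass to global cohomology. Let $p$ be odd and $i\ge2$. Then $\Z_p(i)(\Z)$ is the Galois cohomology of $\Q_p$ with coefficients in $\Z_p(i)$, see~\cite[\S5]{HRW22} and~\cite[\S8]{BL22}. In imitation of the Dundas--Goodwillie--McCarthy square, define
\[
\Z(i)(R)^\wedge_p=R\Gamma_{\text{\'et}}(\Z[1/p],\Z_p(i))\times_{\Z_p(i)(\Z)}\Z_p(i)(R)\,.
\]
Write $H^s_{\mathrm{gl}}(i)$ for its cohomology. These groups map to $\Omega^s_{i-s}\otimes\Q$ by the trace and \eqref{eq:HKR}.

\begin{corollary}\label{cor:zeta}
Let $p$ be odd and let $i\ge2$ be even. Then the image of the trace on $H^s_{\mathrm{gl}}(i)$ contains $d\Omega^{s-1}_{i-s}$ with finite index $\iota^s_{\mathrm{gl}}(i)$, and
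\[
\prod_s\Big(\,|H^s_{\mathrm{gl}}(i)_{\tors}|\cdot\iota^s_{\mathrm{gl}}(i)\Big)^{(-1)^s}\doteq\zeta(1-i)\,\Gamma_R(i)\,.
\]
\end{corollary}

\begin{proof}
The complex $G=R\Gamma_{\text{\'et}}(\Z[1/p],\Z_p(i))$ has finite cohomology, and $\chi(G)\doteq\zeta(1-i)$ by the theorem of Mazur--Wiles~\cite{MW84}. The cofiber of $L\to C\to\Z(i)(R)^\wedge_p$ is an extension of $G$ by $C'$. Its Euler characteristic is therefore $\chi(G)\chi(C')$. The last paragraph of the preceding proof now applies without change.
\end{proof}

\section{Orders of algebraic K-groups}\label{sec:K}

By Theorem~\ref{thm:main}(1), the $i$-th layer of the filtration of $\TC(R,\Z)$ has homotopy in degrees $i+1$ through $2i-1$. It vanishes for $i\le1$ by Proposition~\ref{prop:filtration}. We therefore have a strongly convergent spectral sequence
\begin{equation}\label{eq:motSS}
H^s(i)\Longrightarrow\K_{2i-s}(R,\Z;\Z_p)\,,
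\end{equation}
with differentials $H^s(i)\to H^{s+2k+1}(i+k)$ for $k\ge1$.

\subsection{Complex K-theory}

\begin{proposition}\label{prop:heightone}
Suppose that $n=1$ and $|y_1|=2d$, and let $i\ge2$. Then $\K_{2i-2}(R,\Z;\Z_p)\cong H^2(i)$, and this group is finite. There is an exact sequence
\[
0\to H^3(i)\to\K_{2i-3}(R,\Z;\Z_p)\to H^1(i-1)\to0\,,
\]
in which $H^3(i)$ is the torsion subgroup. Moreover,
\[
\frac{|\K_{2i-2}(R,\Z;\Z_p)|}{|\K_{2i-3}(R,\Z;\Z_p)_{\tors}|}\doteq\prod_{0<k<\frac{i-1}{d}}k\,(i-1-kd)\,.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:main}, the spectral sequence \eqref{eq:motSS} is concentrated in $s=1,2,3$, so it collapses. For $s\ge2$ we have $d\Omega^{s-1}=0$. Thus $H^s(i)$ is finite and $\iota^s(i)=1$. The group $H^1(i)$ is torsion-free and $\iota^1(i)=1$. Theorem~\ref{thm:main}(3) therefore reads $|H^2(i)|/|H^3(i)|\doteq\Gamma_R(i)$. Example~\ref{ex:n1} evaluates the right-hand side.
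\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ku}]
The groups $\K_*(\ku,\Z)$ are finitely generated, by Dwyer's argument~\cite{Dwy80}. Their $p$-completions are the homotopy groups of $\TC(\ku_{(p)},\Z_{(p)})$. Apply Proposition~\ref{prop:heightone} at every prime, with $d=1$ and with $i+1$ in place of $i$. This gives the first formula.

For the second formula, fix an odd prime $p$ and complete at $p$. Consider the two boundary maps
\[
\K_{4k-1}(\Z)\to\K_{4k-2}(\ku,\Z)\qquad\text{and}\qquad\K_{4k-2}(\Z)\to\K_{4k-3}(\ku,\Z)\,.
\]
The first vanishes because $\K_{4k-1}(\Z)$ is the image of $J$, which comes from the sphere spectrum and so lifts to $\K(\ku)$. The second factors through $\TC_{4k-2}(\Z)$. This group is zero, because the even homotopy of $\TC(\Z)$ lies in degrees divisible by $2p-2$~\cite{BM94}.

The group $\K_{4k-3}(\Z)$ has no $p$-torsion. It follows that
\[
|\K_{4k-2}(\ku)|\doteq|\K_{4k-2}(\ku,\Z)|\cdot|\K_{4k-2}(\Z)|,\qquad
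\K_{4k-3}(\ku)_{\tors}\cong\K_{4k-3}(\ku,\Z)_{\tors}\,.
\]
The order of $\K_{4k-2}(\Z)$ is the numerator of $\zeta(1-2k)$, up to sign and a power of two. For these facts about $\K_*(\Z)$, see~\cite[Theorem~VI.10.1]{Wei13}. Now apply the first formula with $i=2k-1$.
\end{proof}

\begin{example}\label{ex:low}
In low degrees Theorem~\ref{thm:ku} can be checked without the motivic filtration. The $w$-th layer of $\TC(\ku,\Z)$ is the $p$-completion of $\Sigma(\THH(\Z)\otimes S^{2w})_{hC_w}$. In odd degrees less than $9$, these layers contribute only infinite cyclic groups, in degrees $2w+1$, and these support no differentials.

In degree $6$, the layers $w=1,2$ contribute groups of orders $2$ and $2$. In degree $8$, the layers $w=1,2,3$ contribute groups of orders $3$, $4$ and $3$. The only torsion in degree $9$ is a group $\Z/2$ in the layer $w=2$, and it cannot hit the group $\Z/3$ in the layer $w=3$. Hence $\K_3$, $\K_5$ and $\K_7$ of the pair $(\ku,\Z)$ are infinite cyclic. The groups $\K_4$, $\K_6$ and $\K_8$ have orders $1$, $4$ and $36$, as predicted.
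\end{example}

\subsection{The Adams summand and \texorpdfstring{$\BP\langle2\rangle$}{BP<2>}}\label{sec:separate}

For forms of $\BP\langle n\rangle$, the top cohomology group is sparse.

\begin{lemma}\label{lem:sparse}
Let $p$ be odd, and let $R$ be an $\E_1$-$\MU$-algebra form of $\BP\langle n\rangle$ with $n\ge1$. Then $H^{n+2}(i)=0$ unless $i\equiv n+1\pmod{p-1}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:AK} for $\Z$, the complexes $\Z_p(i)(\Z)$ have cohomology in degrees $\le2$ and vanish for $i<0$. By Theorem~\ref{thm:main}, the complexes $\Z_p(i)(R)$ then have cohomology in degrees $\le n+2$ and vanish for $i<0$. In the top degree $n+2$, forming the cofiber of $p$ or of $v_k$ is the same as forming the ordinary quotient.

Theorem~\ref{thm:AK} shows that $H^{n+2}(\Z_p(*)(R))/(p,v_1,\dots,v_n)$ lies in weights congruent to $n+1$ modulo $p-1$. Each $v_k$ has positive weight divisible by $p-1$. By the graded Nakayama lemma, $H^{n+2}(\Z_p(i)(R)/p)$ vanishes in all other weights.

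It now suffices to show that the boundary map
\[
\delta\colon H^{n+1}(\Z_p(i)(\Z)/p)\longrightarrow H^{n+2}(\Z_p(i)(R,\Z)/p)=H^{n+2}(i)/p
\]
is zero for all $i$. For $n\ge2$ its source vanishes.

Let $n=1$. The map $\delta$ is $v_1$-linear, and its source is generated over $\F_p[v_1]$ by the class $\partial\lambda_1$ of weight $p$. So we need only show that $H^3(p)=0$. By Lemma~\ref{lem:layers}, a contribution to $H^3(i)$ comes from a group $\Omega^1_w/m$ with $w+1+m\le i-1$. Such a group is zero unless $w\ge p-1$ and $m\ge p$. This forces $i\ge2p+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
Lemma~\ref{lem:sparse} gives $H^3(i)=0$. The group $H^1(i-1)$ is zero because $p-1$ does not divide $i-2$. Now apply Proposition~\ref{prop:heightone} with $d=p-1$.
\end{proof}

\begin{corollary}\label{cor:BP2}
Let $p\ge5$, and let $R$ be an $\E_1$-$\MU$-algebra form of $\BP\langle2\rangle$. Let $i\ge2$ with $i\not\equiv2,3\pmod{p-1}$. Then $\K_{2i-2}(R,\Z;\Z_p)$ and $\K_{2i-3}(R,\Z;\Z_p)$ are finite, and
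\[
\frac{|\K_{2i-2}(R,\Z;\Z_p)|}{|\K_{2i-3}(R,\Z;\Z_p)|}\doteq
\prod_{j=1}^{2}\ \prod_{0<k<\frac{i-1}{p^j-1}}k\,\big(i-1-k(p^j-1)\big)\cdot\prod_{\substack{a,b\ge1\\ m\ge2}}\frac{m}{m-1}\,.
\]
In the last product, $m=i-1-a(p-1)-b(p^2-1)$.
\end{corollary}

\begin{proof}
All congruences are modulo $p-1$. The only possible differentials in \eqref{eq:motSS} have the form $H^1(j)\to H^4(j+1)$. The source is zero unless $j\equiv1$. By Lemma~\ref{lem:sparse}, the target is zero unless $j\equiv2$. So the spectral sequence collapses.

The hypothesis on $i$ gives $H^1(i-1)=H^4(i)=H^4(i+1)=0$. The two K-groups are therefore $H^2(i)$ and $H^3(i)$. We have $\Omega^1_{i-2}=0$ and $d\Omega^2=0$. Hence both groups are finite, and all the indices $\iota^s(i)$ equal $1$. Now apply Theorem~\ref{thm:main}(3) and Example~\ref{ex:n2}. The case $m=1$ does not occur, because $i\not\equiv2$.
\end{proof}

\begin{remark}
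In the degrees excluded from Theorem~\ref{thm:ell}, Proposition~\ref{prop:heightone} still gives the ratio of the two orders. The missing information is the order of $H^3(i)$. By Theorem~\ref{thm:AK}, this group is nonzero for infinitely many $i$. It is the height one counterpart of the groups $H^2(\Q_p,\Z_p(i))$, whose orders are given by the von Staudt--Clausen theorem. A formula for its order would determine the order of the torsion in every relative K-group of $\ell$.
\end{remark}

\end{document}
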